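# Configurations on an elliptic curve. $i$-acyclic annuli. Galois symbols

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a complex elliptic curve, $E^\circ=E\setminus\{0\}$, and $p$ a prime. Write $F_n(\cdot)$ for the space of ordered configurations of $n$ points. Arabia calls a space $U$ *$i$-acyclic* when $H_c(U)\to H(U)$ is zero. For such a surface, his splitting theorem shows that no nonzero class of $U^n$ dies on $F_n(U)$. The surface $E^\circ$ is not $i$-acyclic, but we show that, modulo $p$, its $i$-acyclic open subsets decide which products of degree one classes survive.

*Theorem (3.2.1). For $n\ge 2p$, a class of $H^1(E;\mathbb F_p)^{\otimes n}$ dies on $F_n(E^\circ)$ if and only if it dies on $U^n$ for every $i$-acyclic open $U\subset E^\circ$.*

Suppose now that $E$ has complex multiplication and that $p$ is inert in $\operatorname{End}(E)$. Such curves exist for every $p$.

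– For restriction to the generic point, we show that the nonvanishing theorems of Bloch–Esnault and Farb–Kisin–Wolfson do not extend to all primes of good reduction.

*Theorem (3.3.1). For $k\ge 2p$, the whole of $H^k(E^n;\mathbb F_p)$ dies on a dense Zariski open subset of $E^n$.*

– For Milnor $K$-groups, we disprove the Kato–Somekawa injectivity conjecture for abelian varieties.

*Theorem (4.2.1). For $n\geq 2p$, the Galois symbol $K(F;E,\dots,E)/p\to H^n(F,E[p]^{\otimes n})$ is zero for every field $F\supset\mathbb C$. Its source is nonzero for $F=\mathbb C(E^n)$.*

## 0. Introduction

This work addresses three questions, in which $p$ is a prime.

- If a smooth complex projective variety $X$ carries a nonzero holomorphic $k$-form, must some class of $H^k(X;\mathbb F_p)$ survive at the generic point?
- Is the Galois symbol of Kato and Somekawa injective for abelian varieties?
- Does Totaro's degeneration theorem for configuration spaces hold modulo $p$, at least for curves?

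We answer all three negatively, for every $p$. The answers come from a single relation in the cohomology of $F_n(E^\circ)$.

**0.1. Restriction to the generic point.** With rational coefficients the first question has a positive answer by Hodge theory. Modulo $p$, Bloch and Esnault [BE] proved nonvanishing for good *ordinary* reduction at $p$, under a torsion-freeness hypothesis that abelian varieties satisfy. Their theorem underlies the known constructions of infinite Chow groups modulo $p$ [Sc, T2]. Farb, Kisin and Wolfson [FKW] removed ordinarity at primes of good unramified reduction that are large compared with $k$. Gabber [G] treated very general products of elliptic curves.

Neither ordinarity nor the lower bound on $p$ can simply be dropped. Let $\nu$ be the number of lines of $H_1(E;\mathbb F_p)$ stable under $\operatorname{End}(E)$.

**Theorem (3.3.1).** *For $k\ge2p$, the image of $H^k(E^n;\mathbb F_p)$ in $H^k(\mathbb C(E^n),\mathbb F_p)$ has dimension at most $\nu\binom nk$. In particular it is zero when $p$ is inert in $\operatorname{End}(E)$.*

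For instance, the image is zero for $y^2=x^3-x$ when $p\equiv3 \pmod 4$, and for the Fermat cubic when $p\equiv 2\pmod 3$. These curves are defined over $\mathbb Q$ and have good reduction at these primes.

**0.2. The Galois symbol.** Following Kato, Somekawa [So] attached to semi-abelian varieties $G_1,\dots,G_n$ over a field $F$ a group $K(F;G_1,\dots,G_n)$ and, for $N$ invertible in $F$, a map
$$s_N:K(F;G_1,\dots,G_n)/N\longrightarrow H^n(F,G_1[N]\otimes\cdots\otimes G_n[N]),$$
conjectured to be injective. When every $G_i$ is $\mathbb G_m$, this is the norm residue theorem [V]. Spieß and Yamazaki [SY] found a counterexample with non-split tori. To our knowledge, the case of abelian varieties had remained open.

**Theorem (4.2.1).** *If $p$ is inert in $\operatorname{End}(E)$ and $n\ge2p$, then $s_p$ is not injective for $G_1=\dots=G_n=E$ over $\mathbb C(E^n)$. The same holds over a finitely generated subfield.*

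**0.3. The role of $i$-acyclic spaces.** Arabia [A] studies configurations on a general space by means of $i$-acyclic ones, whose long exact sequences split. Three $i$-acyclic spaces appear below.

- The line supplies an explicit filtered algebra of Borel–Moore classes (1.4).
- The half-plane, whose configuration spaces have no compactly supported cohomology, supplies relations among them (1.3.1).
- The annuli in $E^\circ$ detect the classes that remain (3.2.1).

The first two are combined in a complex that is exact in a range (2.2.1). Modulo $p$, annuli define only $p+1$ lines in $H_1(E)$, and complex multiplication at an inert prime preserves none of them.

**0.4. Leray spectral sequences.** Totaro [T1] proved that, for $X$ smooth and projective, the rational Leray spectral sequence of $F_n(X)\subset X^n$ has only one nontrivial page of differentials. The proof uses weights; see [CH] for $\ell$-adic models obtained from weights, and [BR] for abelian arrangements. Proposition 5.1.1 shows that the statement fails over $\mathbb F_p$ for every elliptic curve once there are $2p+1$ points.

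**0.5. Related work and borrowed tools.** Arabia's theorem was extended by Petersen [P] and applied to stability by Bibby and Gadish [BG]. The classes attached to loops in 1.3 go back to Beilinson (see [DG, §3]), and were used for surfaces in [M, BMW]. The basis in 1.4 is the multilinear case of Radford's [R]. The proof of 2.2.1 is modelled on the leading term argument for centralizers in free algebras [Be]. The use of correspondences in 4.2 is that of Bloch and Srinivas [BS].

We do not determine the least degree in which vanishing begins. For $p=2$ it is at most $3$ (5.2). Our results do not concern the symbol for two abelian varieties, or over local or number fields.

## 1. Borel–Moore classes attached to loops

**Warning.** *Unless otherwise indicated, coefficients are in $\mathbb F_p$.*

### 1.1. Two facts on $i$-acyclic spaces

The product of any space with $\mathbb R$ or $\mathbb R_{\ge0}$ is $i$-acyclic. We use two consequences of Arabia's splitting theorem, both valid over any field.

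**(A1)** *If $U$ is an $i$-acyclic oriented surface, then $H^*(U^n)\to H^*(F_n(U))$ is injective.*

This is Poincaré dual to the surjectivity of $H_c(F_n(U))\to H_c(U^n)$ [A, §3.1, §4.2].

**(A2)** *For $n\geq1$, we have $H_c(F_n(\mathbb R\times\mathbb R_{\ge0}))=0$* [A, §6.5].

### 1.2. The algebra of a pointed complex

Let $(Y,*)$ be a finite pointed complex and $S$ a finite set. The one-point compactification of $F_S(Y\setminus *)$ is the quotient of the smash power $Y^{\wedge S}$ by its fat diagonal. It is therefore functorial for all pointed maps. Put
$$\mathcal A_Y(S)=H^{BM}_{|S|}\big(F_S(Y\setminus *)\big)\otimes{\textstyle\bigwedge^{|S|}}\mathbb Z^S .$$
For disjoint $S$ and $S'$, take the cross product and restrict it to the open subset $F_{S\sqcup S'}\subset F_S\times F_{S'}$. This defines a product
$$\mathcal A_Y(S)\otimes\mathcal A_Y(S')\to\mathcal A_Y(S\sqcup S').$$
It is associative and natural in $Y$. It is commutative without signs, because of the factor $\bigwedge^{|S|}\mathbb Z^S$.

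For $Y=(E,0)$ and $S=\{1,\dots,n\}$, Poincaré duality identifies $\mathcal A_E(S)$ with $H^n(F_n(E^\circ))$. Products correspond to cup products of pullbacks, up to signs depending only on the sets involved.

### 1.3. The coefficients of a loop

A *word* is a finite sequence of distinct letters. Let $S^1=[0,1]/\partial$. The components of $F_S((0,1))$ are the open simplices $\{t_{w_1}<\dots<t_{w_k}\}$, where $w$ runs over the orderings of $S$. Oriented as open subsets of $\mathbb R^S$, they give a basis $(A_w)$ of
$$R(S):=\mathcal A_{S^1}(S).$$
For a based loop $\gamma:S^1\to Y$, put $\gamma_w=\gamma_*A_w\in\mathcal A_Y(S)$. Thus $\gamma_\emptyset=1$, and for a single letter $s$ the element $\gamma_s$ is the class of $\gamma$ in $H_1(Y)$.

**1.3.1. Proposition.** *Let $\gamma,\delta$ be based loops in $Y$.*

a) *If $w,w'$ have no common letter, then $\gamma_w\gamma_{w'}=\sum\gamma_{u}$, summed over the shuffles $u$ of $w$ and $w'$.*

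b) *We have $(\gamma\delta)_w=\sum_{w=w'w''}\gamma_{w'}\delta_{w''}$.*

c) *The element $\gamma_w$ depends only on the class of $\gamma$ in $\pi_1(Y,*)$.*

*Proof.* (a) After the diagonals are removed, the product of the simplices of $w$ and $w'$ is the union of the simplices of their shuffles.

(b) The pinch map $S^1\to S^1\vee S^1$ induces restriction to the configurations avoiding $1/2$. This cuts the simplex of $w$ into the products of simplices indexed by the factorizations $w=w'w''$. Now apply $\gamma\vee\delta$.

(c) A null-homotopic loop extends to a closed disc with base point on its boundary. Removing that point leaves $\mathbb R\times\mathbb R_{\geq0}$. By (A2), all coefficients of such a loop on nonempty words vanish.

The right side of (b) defines an associative product on families $[\gamma]=(\gamma_w)_w$, whose unit is the family of a null-homotopic loop. Let $\bar\delta$ be the reverse of $\delta$. If $\gamma\simeq\delta$, then $[\gamma][\bar\delta]=1=[\bar\delta][\delta]$, so $[\gamma]=[\delta]$. ∎

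For a set $I$ of letters, we write $A^I=\prod_{s\in I}A_s$ and $\gamma^I=\prod_{s\in I}\gamma_s$. By (a),
$$\gamma^I=\sum_{w\text{ an ordering of }I}\gamma_w. \tag{1}$$

### 1.4. The case of the line

The following lemma makes the splitting for the $i$-acyclic space $\mathbb R$ explicit. Fix a total order on the letters. Call a nonempty word *Lyndon* if it begins with its least letter.

**1.4.1. Lemma.** *The products $A_{\ell_1}\cdots A_{\ell_r}$, where $\{\ell_1,\dots,\ell_r\}$ is a set of Lyndon words whose letters partition $S$, form a basis of $R(S)$.*

*Proof.* Cut an ordering $w$ of $S$ before each left-to-right minimum. This gives its unique factorization $w=\ell_1\cdots\ell_r$ into Lyndon words with decreasing initial letters.

Every letter of $\ell_j$ exceeds the initial letters of $\ell_{j+1},\dots,\ell_r$. Hence $w$ is the lexicographically largest shuffle of the $\ell_j$, and it occurs once. By 1.3.1(a), the transition matrix to the basis $(A_w)$ is unitriangular. ∎

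We call these products *monomials*. The *excess* of a monomial is $\sum_j(|\ell_j|-1)$. Three properties are immediate.

- Excess is additive under products.
- For $w\ne\emptyset$, the element $A_w$ is a combination of monomials of excess at most $|w|-1$.
- Each monomial is uniquely $\mu A^I$, where $\mu$ is a product of Lyndon words of length at least $2$. If the excess is $x$, then $\mu$ involves at most $2x$ letters.

## 2. The commutation complex

### 2.1. Definitions

Introduce a symbol $B_w$ for each nonempty word, and put
$$M(S)=\bigoplus_{w}R(S\setminus w)\,B_w,$$
the sum running over the nonempty words with letters in $S$. For $|w|\ge2$, put
$$C_w=\sum_{\substack{w=w'w''\\ w',\,w''\neq\emptyset}}\big(A_{w'}B_{w''}-A_{w''}B_{w'}\big).$$
Let $C(S)\subset M(S)$ be the span of the elements $rC_w$ with $r\in R(S\setminus w)$.

Two based loops $\alpha,\beta$ in $Y$ define a linear map
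$$\operatorname{ev}_{\alpha,\beta}:M(S)\to\mathcal A_Y(S),\qquad rB_w\longmapsto\alpha_*(r)\,\beta_w .$$
By 1.3.1(b), it sends $C_w$ to $(\alpha\beta)_w-(\beta\alpha)_w$. By 1.3.1(c),
$$\operatorname{ev}_{\alpha,\beta}\ \text{ vanishes on } C(S)\text{ whenever }\alpha,\beta\text{ commute in }\pi_1(Y).\tag{2}$$

Let $\iota$ be the identity loop of $S^1$, and write $\operatorname{ev}_m=\operatorname{ev}_{\iota,\iota^m}$. We obtain the *commutation complex*
$$C(S)\hookrightarrow M(S)\xrightarrow{\ (\operatorname{ev}_m)\ }\prod_{m\geq0}R(S).$$
If $r$ is a monomial of excess $x$, give $rB_w$ excess $x+|w|-1$. Let $M_{\le d}(S)$ be the span of these terms of excess at most $d$.

### 2.2. Exactness

**2.2.1. Theorem.** *Suppose $|S|\ge2d+2$. Every element of $M_{\le d}(S)$ annihilated by all the $\operatorname{ev}_m$ belongs to $C(S)$.*

We need a combinatorial lemma. On the words of length $k$ in an alphabet $Z$, join $w_1\cdots w_k$ to $w_2\cdots w_{k+1}$ whenever the $k+1$ letters are distinct.

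**2.2.2. Lemma.** *If $|Z|\ge2k$, this graph is connected.*

*Proof.* Two words without a common letter are connected, by sliding along their concatenation. Hence two orderings of the same set are connected, through a third word disjoint from both. Finally, an edge exchanges the first letter for any unused letter, so we can pass from any $k$-element subset to any other. ∎

*Proof of 2.2.1.* Let $\Phi\ne0$ be such an element. We argue by induction on the greatest length $k$ of a word $w$ for which $B_w$ occurs in $\Phi$. By 1.4, the part of $\Phi$ of length $k$ is uniquely of the form
$$\Phi_k=\sum_\mu\ \sum_{w}c_{\mu,w}\;\mu\,A^{Z_\mu\setminus w}B_w .$$
Here $\mu$ is a product of Lyndon words of length at least $2$, of excess at most $d-k+1$. The set $Z_\mu$ consists of the letters of $S$ not used by $\mu$, and $w$ runs over the words of length $k$ in $Z_\mu$. In particular,
$$|Z_\mu|\ge|S|-2(d-k+1)\ge2k.\tag{3}$$

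*The coefficients sum to zero.* By 1.3.1(b),
$$(\iota^m)_w=\sum_{j}\binom mj\sum_{w=w^1\cdots w^j}A_{w^1}\cdots A_{w^j},$$
where the inner sum runs over the factorizations into $j$ nonempty words. Consider the finite difference
$$\nabla_k=\sum_{m=0}^k(-1)^{k-m}\binom km\operatorname{ev}_m .$$
It selects the term $j=k$. It therefore sends $B_w$ to $0$ if $|w|<k$, and to $A_{w_1}\cdots A_{w_k}$ if $|w|=k$. Consequently
$$0=\nabla_k\Phi=\sum_\mu\Big(\sum_wc_{\mu,w}\Big)\mu A^{Z_\mu}.$$
By 1.4.1, we get $\sum_wc_{\mu,w}=0$ for every $\mu$.

*The top part can be removed.* By (3) and 2.2.2, the element $\Phi_k$ is now a linear combination of differences along edges,
$$\mu\,A^{Z_\mu\setminus u}\big(A_{u_1}B_{u_2\cdots u_{k+1}}-A_{u_{k+1}}B_{u_1\cdots u_k}\big),$$
where $u$ is a word of length $k+1$ in $Z_\mu$. Such a difference is exactly the part of length $k$ of
$$\mu\,A^{Z_\mu\setminus u}\,C_u\in C(S).$$
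The other terms of this last element have smaller length. All its terms have excess at most $\operatorname{excess}(\mu)+k-1\le d$, and it is annihilated by every $\operatorname{ev}_m$.

Subtracting the corresponding combination from $\Phi$ thus preserves the hypotheses and lowers $k$. When $k=1$, the result is zero. ∎

### 2.3. A relation modulo $p$

**2.3.1. Corollary.** *Let $\alpha,\beta$ commute in $\pi_1(Y)$. Let $S=\{s\}\sqcup V\sqcup W$ with $|V|=p$ and $|W|=p-1$. Then, in $\mathcal A_Y(S)$,*
$$\alpha^W\big(\alpha_s\,\beta^V-\alpha^V\beta_s\big)=0 .$$

*Proof.* Consider
$$\Phi=A^W\Big(A_s\sum_{w\text{ an ordering of }V}B_w\;-\;A^VB_s\Big)\in M_{\le p-1}(S).$$
For a single letter $t$ we have $(\iota^m)_t=mA_t$. So (1) gives
$$\operatorname{ev}_m\Phi=(m^p-m)A^S=0.$$
Since $|S|=2p$, Theorem 2.2.1 with $d=p-1$ shows that $\Phi\in C(S)$. Apply $\operatorname{ev}_{\alpha,\beta}$, and use (2) and (1). ∎

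## 3. Cohomology classes on powers of an elliptic curve

### 3.1. The polynomial of a tensor

Put $H=H^1(E)$. For $x\in H$, write $x_i$ for its pullback under the $i$-th projection. We embed $H^{\otimes n}$ in $H^n(E^n)$ by
$$x^1\otimes\dots\otimes x^n\longmapsto x^1_1\cup\dots\cup x^n_n .$$
Let $P_h\in\operatorname{Sym}^nH$ be the image of a tensor $h$, viewed as a form of degree $n$ on $H_1(E)$. Up to a fixed sign, $P_h(v)$ is the value of $h$ on $v\times\dots\times v$.

Fix a basis $\alpha,\beta$ of $\pi_1(E)=\mathbb Z^2$, and let $a,b\in H$ be the Poincaré dual classes. The Dickson form
$$D=ab^p-a^pb$$
is the product of equations of the $p+1$ lines of $H_1(E)$. A form therefore vanishes on $H_1(E)$ if and only if $D$ divides it.

**3.1.1. Lemma.** *Let $\varphi\in\operatorname{End}(E)$. The tensor $\theta_\varphi=a\otimes\varphi^*b-b\otimes\varphi^*a$ dies on the open set*
$$\{(z_1,z_2)\in E^\circ\times E^\circ: z_1\ne\varphi z_2\}.$$
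*Its polynomial $q_\varphi$ vanishes at $v\neq0$ exactly when $v$ is an eigenvector of $\varphi$.*

*Proof.* The group $H^2(E)$ dies on $E^\circ$. Pull back $a\cup b$ by $z_1-\varphi z_2$. We find that
$$\big(a_1-(\varphi^*a)_2\big)\cup\big(b_1-(\varphi^*b)_2\big)$$
dies on the given open set. The two terms coming from $H^2$ of a single factor also die there, and the remaining terms form $-\theta_\varphi$.

Finally, $q_\varphi(v)=a(v)b(\varphi v)-b(v)a(\varphi v)$ is the determinant of $v$ and $\varphi v$. ∎

Take $\varphi=1$ and apply the lemma to consecutive factors. It follows that the restriction $H^{\otimes n}\to H^n(F_n(E^\circ))$ factors through $\operatorname{Sym}^nH$. Let $J_n\subset\operatorname{Sym}^nH$ be the kernel of the induced map. The sum $J=\bigoplus_nJ_n$ is an ideal, as one sees by forgetting a point.

### 3.2. Detection on $i$-acyclic open subsets

**3.2.1. Theorem.** *Let $n\ge2p$ and $h\in H^{\otimes n}$. The following are equivalent.*

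a) *The class $h$ dies on $F_n(E^\circ)$.*

b) *The class $h$ dies on $U^n$ for every $i$-acyclic open subset $U\subset E^\circ$.*

c) *The form $P_h$ vanishes on the $p+1$ lines of $H_1(E;\mathbb F_p)$.*

*Proof.* (a ⇒ b) The class dies on $F_n(U)\subset F_n(E^\circ)$. Apply (A1).

(b ⇒ c) Every line is spanned by the reduction $v$ of a primitive integral class. This class is the core of an open annulus $U\subset E^\circ$, which is $i$-acyclic. Since $v\times\dots\times v$ comes from $U^n$, we get $P_h(v)=0$.

(c ⇒ a) Corollary 2.3.1, applied to $\alpha,\beta$, says that $a^{p-1}D\in J$. Apply it also to the pairs $\alpha\beta^t,\beta$ for $0\le t<p$. Replacing $a$ by $a+tb$ leaves $D$ unchanged, so
$$(a+tb)^{p-1}D\in J\qquad(t\in\mathbb F_p).$$
The binomial coefficients $\binom{p-1}{j}$ are nonzero modulo $p$. By the Vandermonde determinant, the $p$ forms $(a+tb)^{p-1}$ therefore span $\operatorname{Sym}^{p-1}H$.

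Thus $J$ contains every multiple of $D$ of degree $2p$, and hence of every degree at least $2p$. By (c), $P_h$ is such a multiple. ∎

**3.2.2. Comment.** The equivalence of (a) and (c) shows that the image of $H^{\otimes n}$ in $H^n(F_n(E^\circ))$ has dimension $p+1$ for all $n\geq2p$. With rational coefficients the dimension is $n+1$, since annuli then define infinitely many lines.

### 3.3. Restriction to the generic point

Write $\operatorname{End}(E)=\mathbb Z[\varphi]$, with $\varphi=1$ if $E$ has no complex multiplication. Consider the dense Zariski open subset
$$U_n=\{z\in E^n:\ z_i\ne0\ \text{ for all } i,\quad z_i\ne z_j\ \text{ and }\ z_i\ne\varphi z_j\ \text{ for all } i\ne j\}.$$
Let $\nu$ be the number of lines of $H_1(E)$ stable under $\varphi$.

We say that $p$ is *inert* if $E$ has complex multiplication and $\operatorname{End}(E)/p$ is a field. The characteristic polynomial of $\varphi$ is then irreducible modulo $p$, so $\nu=0$. Every prime is inert in the ring of integers $\mathcal O$ of some imaginary quadratic field, and we may take $E=\mathbb C/\mathcal O$.

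**3.3.1. Theorem.**

a) *For $k\ge2p$, the image of $H^k(E^n;\mathbb F_p)\to H^k(U_n;\mathbb F_p)$ has dimension at most $\nu\binom nk$.*

b) *If $p$ is inert, then $H^k(E^n;\mathbb Z/p^m)\to H^k(U_n;\mathbb Z/p^m)$ is zero for all $m\geq1$ and $k\ge2pm$.*

*Proof.* (a) The Künneth components containing a factor $H^2(E)$ die on $(E^\circ)^n$. The other components are $\binom nk$ copies of $H^{\otimes k}$, pulled back by coordinate projections which map $U_n$ into $U_k$. It therefore suffices to show that $h\in H^{\otimes k}$ dies on $U_k$ whenever $P_h$ vanishes on the $\nu$ stable lines.

Choose a nonzero vector on each line. As $k-2\ge p$, a form of degree $k-2$ can take arbitrarily prescribed values on these $p+1$ vectors. By 3.1.1, $q_\varphi$ is nonzero on the lines which are not stable. Hence there is $h'\in H^{\otimes(k-2)}$ such that $P_h-q_\varphi P_{h'}$ vanishes on all lines.

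By 3.2.1, the tensor $h-\theta_\varphi\otimes h'$ dies on $F_k(E^\circ)$, which contains $U_k$. By 3.1.1, the tensor $\theta_\varphi\otimes h'$ dies on $U_k$. So $h$ dies on $U_k$.

(b) By (a) and the Bockstein sequence, every integral class of degree $2p$ on $E^n$ becomes divisible by $p$ on $U_n$. The group $H^k(E^n;\mathbb Z)$ is spanned by products of classes of degree one. For $k\ge2pm$, each such product contains $m$ factors of degree $2p$, so it becomes divisible by $p^m$ on $U_n$. Finally, $H^k(E^n;\mathbb Z)$ surjects onto $H^k(E^n;\mathbb Z/p^m)$. ∎

By Artin's comparison theorem, the same statements hold in étale cohomology. The restriction to the Galois cohomology of $\mathbb C(E^n)$ factors through $U_n$, which gives the theorem as stated in 0.1.

**3.3.2. Comment.** For $2p\le k\le n$, the variety $E^n$ has nonzero holomorphic $k$-forms. If $E$ has complex multiplication, then $E^n$ has potentially good reduction at $p$, with torsion-free crystalline cohomology. At an inert prime the reduction is supersingular, so ordinarity is the one hypothesis of [BE] that fails.

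## 4. The Galois symbol

### 4.1. Reminders

Let $F$ be a field over which $E$ is defined, and write $K_n(F;E)=K(F;E,\dots,E)$, with $n$ factors. We use the following facts.

**(K1)** [So]. The group $K_n(F;E)$ is generated by symbols $\{P_1,\dots,P_n\}_{F'/F}$, where $F'/F$ is finite and $P_i\in E(F')$. The Galois symbol is given by
$$s_p\{P_1,\dots,P_n\}_{F'/F}=\operatorname{cores}_{F'/F}\big(\delta P_1\cup\dots\cup\delta P_n\big),$$
where $\delta:E(F')\to H^1(F',E[p])$ is the Kummer map.

**(K2)** [RS, §2]. There is a homomorphism $\psi:K_n(F;E)\to CH_0(E^n_F)$ sending $\{P_1,\dots,P_n\}_{F'/F}$ to the push-forward from $F'$ to $F$ of
$$([P_1]-[0])\times\dots\times([P_n]-[0]).$$

### 4.2. Failure of injectivity

Put $X=E^n$ and $L=\mathbb C(X)$. Let $(\eta_1,\dots,\eta_n)\in X(L)$ be the generic point, and put
$$\xi=\{\eta_1,\dots,\eta_n\}_{L/L}\in K_n(L;E).$$

**4.2.1. Theorem.** *Suppose that $p$ is inert and that $n\ge2p$.*

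a) *For every field $F\supset\mathbb C$, the map $s_p:K_n(F;E)/p\to H^n(F,E[p]^{\otimes n})$ is zero.*

b) *The element $\xi$ is nonzero in $K_n(L;E)/p$.*

c) *There is a number field $k_1$, over which $E$ and its $p$-torsion points are defined, such that $s_p$ is not injective over $k_1(E^n)$.*

*Proof.* (a) Let $\kappa\in H^1(E,E[p])$ be the class of the torsor $[p]:E\to E$. Then $\delta P=P^*\kappa$. Hence $\delta P_1\cup\dots\cup\delta P_n$ is the pullback, by the point $(P_1,\dots,P_n)$ of $X$, of the class
$$\kappa_1\cup\dots\cup\kappa_n\in H^n(X;\mathbb F_p)\otimes E[p]^{\otimes n}.$$
This class dies on $U_n$ by 3.3.1. Translations by points of $X(\mathbb C)$ act trivially on cohomology, so it dies on every translate of $U_n$. These translates cover the scheme $X$. The pullback by any field-valued point is therefore zero, and (K1) gives (a).

(b) A cycle $\Gamma\in CH^n(X\times X)$ acts on cohomology by
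$$\Gamma^*u=\mathrm{pr}_{1*}\big([\Gamma]\cup\mathrm{pr}_2^*u\big).$$
This action preserves both the lattice $H^n(X;\mathbb Z)$ and the line $H^{n,0}(X)$. Its eigenvalue $\lambda(\Gamma)$ on that line is therefore an algebraic integer, and $\lambda$ is additive.

Suppose that $\Gamma$ is supported on $Z\times X$, with $Z\subsetneq X$ Zariski closed. Then every class $\Gamma^*u$ dies on $X\setminus Z$. By Hodge theory, a nonzero holomorphic $n$-form has nonzero complex cohomology class on every dense Zariski open subset. Hence $\lambda(\Gamma)=0$.

The group $CH_0(X_L)$ is the quotient of $CH^n(X\times X)$ by the cycles with such supports. We thus obtain a homomorphism
$$\lambda:CH_0(X_L)\to\overline{\mathbb Z},$$
where $\overline{\mathbb Z}$ is the ring of algebraic integers.

The cycle $\psi(\xi)$ is represented by the external product of $n$ copies of $\Delta_E-E\times\{0\}$. Each factor acts as the identity on $H^1(E)$, so $\lambda(\psi(\xi))=1$. Since $1/p$ is not an algebraic integer, $\psi(\xi)$ is not divisible by $p$. Neither is $\xi$.

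(c) The curve $E$, its $p$-torsion points and $\varphi$ are defined over a number field, and so is $U_n$. The étale cohomology of $U_n$ is the same over $\overline{\mathbb Q}$ as over $\mathbb C$. Over $\overline{\mathbb Q}$, it is the direct limit of the cohomologies over number fields. Thus $\kappa_1\cup\dots\cup\kappa_n$ dies on $U_n$ over some number field $k_1$.

The symbol of the generic point over $k_1(E^n)$ is then annihilated by $s_p$. Its image under $\psi$ becomes $\psi(\xi)$ after extension of scalars to $L$, so by the proof of (b) it is not divisible by $p$. ∎

**4.2.2. Corollary.** *Under the same hypotheses, the cycle class map*
$$CH_0(X_L)/p\longrightarrow H^{2n}_{\text{ét}}(X_L,\mu_p^{\otimes n})$$
*is not injective.*

*Proof.* The cycle $\psi(\xi)$ is nonzero modulo $p$. It is also represented by the external product of $n$ copies of $\Delta_E-E\times\{0\}-\{0\}\times E$. The class of this product lies in $H^n(X)\otimes H^n(X)$, so it dies on $U_n\times X$ by 3.3.1. ∎

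## 5. Complements

### 5.1. The Leray spectral sequence modulo $p$

**5.1.1. Proposition.** *Let $E$ be any complex elliptic curve and let $n\ge2p$. The Leray spectral sequence of $F_{n+1}(E)\subset E^{n+1}$ with coefficients in $\mathbb F_p$ has a nonzero differential $d_r$ with $r\ge3$.*

*Proof.* The bottom row of the second page is $H^*(E^{n+1})$. The next row is the sum of the cohomologies of the diagonals, and $d_2$ is the sum of their Gysin maps [T1]. The bottom row of the third page is thus the quotient of $H^*(E^{n+1})$ by the ideal generated by the classes
$$(a_i-a_j)\cup(b_i-b_j).$$
The bottom row of the last page is the image of $H^*(E^{n+1})$ in $H^*(F_{n+1}(E))$. It suffices to find a class outside the ideal which dies on $F_{n+1}(E)$.

Choose $h\in H^{\otimes n}$ with $P_h=a^{n-p-1}D$. The map
$$f(z_0,\dots,z_n)=(z_1-z_0,\dots,z_n-z_0)$$
sends $F_{n+1}(E)$ into $F_n(E^\circ)$. By 3.2.1, $f^*h$ dies on $F_{n+1}(E)$.

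Now choose $v\in H_1(E;\overline{\mathbb F}_p)$ with $P_h(v)\ne0$. The rule $x_i\mapsto x(v)t_i$ defines a ring homomorphism from $H^*(E^{n+1})$ to the exterior algebra over $\overline{\mathbb F}_p$ on $t_0,\dots,t_n$. It annihilates the ideal. It sends $f^*h$ to
$$P_h(v)\,(t_1-t_0)\cdots(t_n-t_0)\ne0. \qquad ∎$$

### 5.2. The prime 2

For $p=2$, a direct computation with symbols gives the Dickson relation at the generic point one degree earlier. It also provides an independent check on the generic vanishing deduced from 2.3.1.

**5.2.1. Proposition.** *If $E$ is the Fermat cubic, then $H^3(E^3;\mathbb F_2)$ dies at the generic point. Consequently 4.2.1 also holds for this curve with $p=2$ and $n=3$.*

*Proof.* Write $E$ as $y^2=(x-e_1)(x-e_2)(x-e_3)$. Take for $a,b$ the square classes of $x-e_1$ and $x-e_2$; they form a basis of $H$. Let $g$ be the square class of $x_1-x_2$ in $\mathbb C(E^3)$.

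Apply the Steinberg relation to $(x_1-e_j)/(x_1-x_2)$, for $j=1,2$. Since $-1$ is a square, it gives
$$a_1a_2=g\,(a_1+a_2),\qquad b_1b_2=g\,(b_1+b_2).$$
By 3.1.1 we also have $a_ib_3=b_ia_3$ for $i=1,2$. Hence
$$a_1a_2b_3=g\,(a_1+a_2)\,b_3=g\,(b_1+b_2)\,a_3=b_1b_2a_3 .$$
So the kernel $N$ of the restriction of $H^{\otimes3}$ to the generic point contains a tensor with polynomial $D$.

Let $\varphi$ be an automorphism of $E$ of order $3$, and let $v\in H_1(E;\mathbb F_4)$ be an eigenvector. The kernel of the map $H^{\otimes3}\to\mathbb F_4$, $h\mapsto P_h(v)$, consists of the tensors whose polynomial is divisible by $q_\varphi$. It lies in $N$ by 3.1.1.

The image of $N$ in $\mathbb F_4$ is nonzero, because $D(v)\ne0$. It is stable under multiplication by a primitive cube root of unity, because $N$ is stable under the automorphism $(\varphi,1,1)$ of $E^3$. Hence $N=H^{\otimes3}$. The other Künneth components die on $(E^\circ)^3$.

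The proof of 4.2.1 uses $n\ge2p$ only to obtain vanishing of $H^n(E^n)$ on a dense open subset, which can be chosen over $\overline{\mathbb Q}$. The last assertion follows. ∎
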